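\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Proof}{\noindent{\sc Proof:} }
\newcommand{\EndProof}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
{\Large\bf Integrable systems of hyperplane sections}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

The hyperplane sections of a smooth complex projective variety $Y\subset\PP^n$ move in an $n$-dimensional family. Suppose that $Y$ has even dimension, and that the vanishing cohomology of the sections is non-zero and has Hodge level one. It then defines a family of abelian varieties
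\begin{equation}\label{eq-fibration}
J\longrightarrow U
\end{equation}
over the open set $U$ of smooth sections in the dual projective space $B$. The fibers are the moving parts of the intermediate Jacobians. One can ask when (\ref{eq-fibration}) is an algebraically integrable system.

Three cases are known. For a $K3$ surface one obtains the system of Beauville and Mukai \cite{Be-K3,Mu-symplectic}, and for an abelian surface that of Debarre \cite{Debarre}. For a cubic fourfold the symplectic structure was found by Donagi and Markman \cite{DM}, and a hyperk\"ahler compactification by Laza, Sacc\`a and Voisin \cite{LSV,Sacca}. Between them, these account for three of the four known types of hyperk\"ahler manifolds.

The two-form in the last example comes from $H^{3,1}(Y)$, and its construction is quite general \cite{Markushevich,LSV}. Many Fano varieties have Hodge structures resembling that of the cubic fourfold \cite{BFMT,FM}, and each of them, in each of its embeddings, is a candidate for a new system. To our knowledge, it has not been determined which varieties succeed. We will show that the three known cases are the only ones, in any dimension and codimension.

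\begin{thm}\label{thm-systems}
Let $Y\subset\PP^n$ be a smooth connected variety of even dimension $m\ge2$, not contained in a hyperplane. Suppose that the vanishing cohomology of its hyperplane sections is non-zero and of level one. The following are equivalent:

(i) $J$ has a holomorphic symplectic form for which the fibers of (\ref{eq-fibration}) are Lagrangian, and which extends to a holomorphic two-form on a smooth projective compactification of $J$.

(ii) There is a Lagrangian fibration $X\rightarrow B$ of a projective hyperk\"ahler manifold whose generic fiber is a torsor under an abelian variety isogenous to the generic fiber of (\ref{eq-fibration}).

(iii) $Y$ is a linearly normal $K3$ surface, a linearly normal abelian surface, or a cubic fourfold.
\end{thm}

In section \ref{sec-jacobians} we show that either (i) or (ii) forces the linear sections of $Y$ of codimension two to have finite monodromy. From then on the non-degeneracy of the form is not needed when $m\ge4$. What we prove is a characterization of the cubic fourfold by Hodge theory alone:

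\begin{thm}\label{thm-cubic}
Let $Y\subset\PP^n$ be a smooth connected variety of dimension $m=2p\ge4$, not contained in a hyperplane. Assume that

(i) the vanishing cohomology of the linear sections of codimension two has finite monodromy, and

(ii) the primitive part of $H^m(Y,\QQ)$ is not purely of type $(p,p)$.

\noindent Then $Y$ is a cubic fourfold.
\end{thm}

By a theorem of Deligne, the finite group in (i) is a Weyl group of type $A$, $D$ or $E$. In section \ref{sec-roots} we attach to each root an Abel map into a fiber of (\ref{eq-fibration}). Pulling back the two-form, we find that the image of this map has dimension at least $m$. In section \ref{sec-bounds} we show that this dimension is at most four in types $A$ and $D$, and that $n\le9$ in type $E$. The varieties which remain are within reach of adjunction theory, and the proofs are completed in section \ref{sec-classification}. Section \ref{sec-examples} contains the examples.

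The technique of pulling back the symplectic form by an Abel map is due to Hurtubise \cite{Hu}. Its version with a finite group acting on a lattice is due to Hurtubise and Markman \cite{HM}. Sections of Jacobian fibrations over lines are studied by Koll\'ar and Sacc\`a \cite{KS}. The work closest to ours in method is the preprint \cite{Betti}, where parabolic cohomology, ranks of evaluation maps and root systems are used to bound the second Betti number of compact hyperk\"ahler manifolds of high dimension. We do not use its results. Our theorems concern smooth embedded varieties only: we say nothing about singular $Y$, or about systems such as those of \cite{IM} in which a variety varies with a fixed hyperplane section.

\section{Intermediate Jacobians}\label{sec-jacobians}

\subsection{Definitions}

The following notation is used throughout. Let
\begin{itemize}
\item[-] $Y\subset\PP^n$ be smooth and connected of dimension $m=2p\ge2$, not contained in a hyperplane, with hyperplane class $H$.
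\item[-] $M=H^0(\PP^n,\cO(1))$, and $B$ the space of lines in $M$. A point $b\in B$ is spanned by a linear form $s_b$, which cuts out $Y_b\subset Y$. The complement of $U=\{b\mid Y_b \mbox{ is smooth}\}$ is the dual variety $\Delta$, which is irreducible.
\item[-] $G$ be the Grassmannian of lines $\ell\subset B$. We write $M_\ell\subset M$ for the corresponding plane and $Y_\ell\subset Y$ for the base locus of the pencil. Let $G^0\subset G$ be the open set where $Y_\ell$ is smooth of codimension two, and $D$ its complement, which is irreducible.
\item[-] $G_b\cong\PP^{n-1}$ be the set of lines through $b$, and $G_b^0=G_b\cap G^0$. For $b\in U$, the space $G_b$ parametrises the hyperplane sections of $Y_b$, and $D\cap G_b$ is the dual variety of $Y_b$.
\item[-] $P$, $V_b$ and $\Lambda_\ell$ be the rational Hodge structures
\[
H^m(Y)_{\rm prim}(p-1),\qquad H^{m-1}(Y_b)_{\rm van}(p-1),\qquad H^{m-2}(Y_\ell)_{\rm van}(p-1),
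\]
of weights $2$, $1$ and $0$. The vanishing part is the orthogonal complement of the classes restricted from $Y$. We get variations of Hodge structure $V$ on $U$ and $\Lambda$ on $G^0$.
\item[-] $J\rightarrow U$ be an abelian scheme with $H^1(J_b,\QQ)=V_b$, when $V$ has level one, that is, only the types $(1,0)$ and $(0,1)$. The choice of $J$ in its isogeny class will not matter. We write $\bar J$ for a smooth projective compactification.
\end{itemize}
For a local system on a Zariski open subset of a line, $j_*$ denotes its direct image on the whole line.

\subsection{Pencils}

The three Hodge structures are linked by the Leray spectral sequence of a Lefschetz pencil.

\begin{prop}\label{prop-pencils}
(a) If $V\neq0$, then $\Delta$ is a hypersurface, and for general $\ell$ there is an isomorphism of Hodge structures
\begin{equation}\label{eq-katz}
H^1(\ell,j_*V)\cong P\oplus\Lambda_\ell(-1),
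\end{equation}
compatible with monodromy. The inclusion of $P$ is the restriction to $\ell$ of a morphism of mixed Hodge structures $P\rightarrow H^1(U,V)$.

(b) For general $b$, and a general line $\PP^1\subset G_b$, the Hodge structure $V_b$ embeds in $H^1(\PP^1,j_*\Lambda)$.

(c) If $V=0$, then $P$ is of type $(1,1)$.
\end{prop}

\Proof The decomposition (\ref{eq-katz}) is that of Katz \cite[\S5]{Katz}; for the Hodge structures, see \cite{Zucker,Arapura}. A primitive class, pulled back to the universal hyperplane section, vanishes on the fibers, and this gives the map to $H^1(U,V)$. Part (b) is the same theorem of Katz, applied to $Y_b$.

If $V=0$, the sheaf $R^{m-1}$ of a Lefschetz pencil is constant, and has no $H^1$. The term $H^2(R^{m-2})$ consists of classes supported on a smooth fiber, and meets the primitive cohomology of $Y$ trivially. The latter therefore embeds in the space of sections of $R^m$ supported at the nodal fibers. This is a sum of copies of $\QQ(-p)$, which proves (c). \EndProof

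We will use the following facts about monodromy \cite[\S5]{Weil1}, \cite[\S4.4]{Weil2}. The local systems $V$ and $\Lambda$, when non-zero, are absolutely irreducible and have no invariants. In particular, $\Lambda$ has finite monodromy if and only if it is of type $(0,0)$. Indeed, finite monodromy makes the Hodge decomposition flat, while type $(0,0)$ makes the intersection form definite.

The monodromy of $V$ is Zariski dense in the symplectic group. For very general $b$, the Mumford--Tate group of $V_b$ therefore contains the symplectic group \cite[Prop.\ 7.5]{De-K3}. When $V$ has level one, it follows that $J_b$ is simple, and that the primitive part of $H^3(J_b,\QQ)$ is zero or an irreducible Hodge structure.

\subsection{Symplectic structures}

Suppose that $V$ is non-zero and of level one. We call a holomorphic two-form on $\bar J$ {\it isotropic} if it vanishes on the fibers $J_b$. Let $\theta$ denote the tautological one-form on $T^*U$.

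\begin{lemma}\label{lemma-forms}
(a) The isotropic forms are the classes of type $(2,0)$ in the weight two part of $H^1(U,V)$. In particular, a non-zero element of $P^{2,0}$ gives a non-zero isotropic form.

(b) For each isotropic form $\sigma$ there is a map of algebraic vector bundles $\varphi:\Lie(J)\rightarrow T^*U$ such that
\begin{equation}\label{eq-exact}
\exp^*\sigma=d(\varphi^*\theta).
\end{equation}
\end{lemma}

\Proof Multiplication by $2$ splits $H^2(J,\QQ)$ into the summands $H^2(U,\QQ)$, $H^1(U,V)$ and $H^0(U,\wedge^2V)$, on which it acts by $1$, $2$ and $4$. The holomorphic two-forms on $\bar J$ are the classes of type $(2,0)$ in the weight two part of $H^2(J)$. The first summand contains no such class, as $U$ is rational, and the third is detected on the fibers. Together with Proposition \ref{prop-pencils}, this gives (a).

It follows that $\exp^*\sigma$ is homogeneous of degree one along the fibers of $\Lie(J)$. Being closed, it is the differential of its contraction with the Euler vector field. In linear fiber coordinates $y_i$, this contraction is $\sum y_i\varphi_i$, where the $\varphi_i$ are one-forms on the base. These define $\varphi$. Since $\varphi$ is the contraction with $\sigma$ along the zero section, it is algebraic. \EndProof

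\begin{prop}\label{prop-finite}
Assume condition (i) or (ii) of Theorem \ref{thm-systems}. Then $\dim J_b=n$, $\dim P^{2,0}=1$, and $\Lambda$ is of type $(0,0)$.
\end{prop}

\Proof The fibers have dimension $n$ because they are Lagrangian. Let $F$ be the canonical extension of the Hodge bundle $V^{1,0}=\Lie(J)^*$ across the smooth part of $\Delta$. For a general line $\ell$, the $(0,2)$ part of $H^1(\ell,j_*V)$ is $H^1(\ell,F^*)$, and $H^0(\ell,F^*)=0$ because $V$ has no invariants \cite{Zucker}. Thus
\[
h^{2,0}\left(H^1(\ell,j_*V)\right)=\deg(F_{|\ell})-n.
\]
We claim that this number is one.

In case (i), the map $\varphi$ is an isomorphism over $U$. The divisor of $\det\varphi$ is then $a\Delta$ for some integer $a$, and $\deg(F_{|\ell})=n+1+ad$, where $d=\deg\Delta$. The local monodromies on $\ell$ are $d$ transvections, so that $H^1(\ell,j_*V)$ has dimension $d-4n$. The inequalities $0\le2(1+ad)\le d-4n$ force $a=0$.

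In case (ii), let $f:X\rightarrow B$ be the fibration. It is flat, and $R^if_*\cO_X\cong\Omega^i_B$ for all $i$, by Matsushita \cite{Matsushita}. These sheaves are locally free, and so commute with restriction to $\ell$. The variety $f^{-1}(\ell)$ is smooth, and the first direct image of its structure sheaf is the canonical extension $F^*_{|\ell}$, by Koll\'ar \cite{Kollar}. Hence $\deg(F_{|\ell})=n+1$.

In both cases, the symplectic form is non-zero on the $(n+1)$-dimensional variety lying over $\ell$, and vanishes on the fibers. It gives a non-zero class of type $(2,0)$ in $H^1(\ell,j_*V)$. This class is restricted from a global one, and so is invariant under monodromy as $\ell$ varies. As $\Lambda$ has no invariants, it lies in the summand $P$ of (\ref{eq-katz}). The other summand then has no $(2,0)$ part. \EndProof

\section{Root systems}\label{sec-roots}

In this section and the next, we assume that
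\begin{equation}\label{eq-assumption}
\Lambda \mbox{ is of type } (0,0), \qquad P \mbox{ is not of type } (1,1).
\end{equation}
By Proposition \ref{prop-pencils}, $V$ is then non-zero and of level one, $\Lambda$ is non-zero, and $P^{2,0}\neq0$. In particular $D$ is a divisor. We fix a non-zero isotropic form $\sigma$, with its associated map $\varphi$.

\subsection{Abel maps}

Let $Q\subset\Lambda_\ell$ be the lattice generated by the vanishing cycles of a Lefschetz pencil on $Y_b$. It comes from the kernel of $H_{m-2}(Y_\ell,\ZZ)\rightarrow H_{m-2}(Y,\ZZ)$, and so is preserved by the monodromy over $G^0$. Up to sign the intersection form is positive definite, and the vanishing cycles have square two and are conjugate. As in \cite[\S4.4]{Weil2}, $Q$ is the root lattice of an irreducible root system $\Phi$ of type $A_k$, $D_k$ or $E_k$. Let $W$ be its Weyl group. The fundamental group of $G^0$ is generated by the conjugates of a loop around $D$. These act by reflections in vectors of $Q$ of square two, which are roots. The monodromy group over $G^0$ is thus $W$, as it is over $G_b^0$ for general $b$.

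Let $\tG\rightarrow G$ be a smooth projective equivariant compactification of the corresponding Galois cover of $G^0$. Let $\LL\rightarrow\tG$ be the pull-back of the universal line, with its evaluation map $e:\LL\rightarrow B$. For general $b$, the fiber $\tG_b=e^{-1}(b)$ is smooth and connected, and is the preimage of $G_b$ in $\tG$.

\begin{lemma}\label{lemma-abel}
There are morphisms $\nu_\lambda:e^{-1}(U)\rightarrow J$ over $U$, for $\lambda\in Q$, with
\[
\nu_{\lambda+\mu}=\nu_\lambda+\nu_\mu,\qquad \nu_{w\lambda}\circ w=\nu_\lambda\quad(w\in W),
\]
and with $\nu_\lambda\neq0$ for $\lambda\neq0$. For each root $r$, the map $\nu_r$ vanishes on the fixed locus of the reflection in $r$.
\end{lemma}

\Proof Over a general line, $J$ has no constant part, so that its group of sections is finitely generated. By the Lefschetz theorem on $(1,1)$-classes, the tensor product of this group with $\QQ$ is the space of Hodge classes in $H^1(\ell,j_*V)$; here we identify $V$ with its dual by the polarization. This space contains $\Lambda_\ell$.

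Apply this to the geometric generic point of $G$. The Galois action on sections is compatible with the monodromy action on their classes. A suitable multiple of the inclusion of $Q$ therefore lifts to an equivariant homomorphism from $Q$ to the group of sections. These sections are defined over the function field of $\tG$, and so give rational sections of the abelian scheme $e^*J$. As $e^{-1}(U)$ is smooth, they are defined everywhere.

On the fixed locus of the reflection in $r$ one has $\nu_r=\nu_{-r}$, that is, $2\nu_r=0$. The last property is obtained by doubling all the $\nu_\lambda$. \EndProof

We call the restrictions $\nu_\lambda:\tG_b\rightarrow J_b$ the {\it Abel maps}. The pull-back $\nu_\lambda^*\sigma$ extends to a holomorphic two-form on the projective manifold $\LL$. Since $\LL$ is a $\PP^1$-bundle,
\begin{equation}\label{eq-descends}
\nu_\lambda^*\sigma \mbox{ is pulled back from } \tG.
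\end{equation}

\subsection{Fixed points and tangent cones}

The Abel map of a root contracts a divisor to the origin. We will see that the directions along which it leaves the origin recover $Y_b$. For cubic threefolds, this is Beauville's description of the singular point of the theta divisor \cite{Be-theta}.

We identify $T_bB$ with $M/\langle s_b\rangle$. Evaluation at a point $x\in Y_b$ defines, up to scale, a covector $\xi_x\in T_b^*B$. The map $x\mapsto[\xi_x]$ is the given embedding of $Y_b$ in its hyperplane. For general $b$, the $\xi_x$ span $T_b^*B$.

\begin{prop}\label{prop-cone}
For general $b$ and every root $r$:

(a) the variety $\nu_r(\tG_b)$ has dimension at least $m$;

(b) the map $\varphi_b:\Lie(J_b)\rightarrow T_b^*B$ is surjective.
\end{prop}

\Proof Let $R\subset\tG$ be a prime divisor dominating $D$ and fixed pointwise by the reflection in $r$. Its preimage $\LL_R\subset\LL$ dominates $B$. We work near a general point of $\LL_R$, where $R\rightarrow D$ is a local isomorphism and $\LL_R\rightarrow B$ is a submersion. Let $z$ be a local equation for $R$ in $\tG$. We can write $\nu_r=\exp(y)$, where $y$ is a local section of $e^*\Lie(J)$ vanishing on $z=0$. Set
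\[
\vartheta=\varphi(y).
\]
This is a local section of $e^*T^*B$, and hence a one-form on $\LL$. By (\ref{eq-exact}), one has $d\vartheta=\nu_r^*\sigma$.

\medskip
\noindent\underline{Step I}: {\it $\vartheta$ is not identically zero.} Suppose that it is. For very general $b$ in the image of our neighbourhood, $\ker\varphi_b$ is a proper subspace containing the values of $y$. A non-zero holomorphic one-form on $J_b$ then pulls back to zero on $\tG_b$. As $J_b$ is simple, $\nu_r$ is constant on $\tG_b$. The constant is zero, because $\tG_b$ meets $\LL_R$. Thus $\nu_r=0$, contrary to Lemma \ref{lemma-abel}.

\medskip
\noindent\underline{Step II}: {\it The leading term of $\vartheta$.} Write $\vartheta=z^au$ with $a\ge1$, where the section $u$ of $e^*T^*B$ is not identically zero on $z=0$. By (\ref{eq-descends}), the form
\[
z^{1-a}d\vartheta=a\,dz\wedge u+z\,du
\]
is pulled back from $\tG$. Contracting with $\partial/\partial z$ and restricting to $z=0$, we find that the restriction of the one-form $u$ to $\LL_R$ is the pull-back of a one-form $\beta$ on $R$. We may regard $\beta$ as a local one-form on $D$.

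At a general point $\ell\in D$, the variety $Y_\ell$ has a single node $x$, and a unique member $s_0\in M_\ell$ of the pencil is singular at $x$. Inside $T_\ell G=\Hom(M_\ell,M/M_\ell)$, one has
\[
T_\ell D=\{\tau\mid \tau(s_0) \mbox{ vanishes at } x\}.
\]
Let $M_x\subset M$ be the space of linear forms vanishing at $x$. Then $T_\ell D$ contains
\[
K=\Hom(M_\ell,M_x/M_\ell).
\]
Take $b\in\ell$ in our neighbourhood. A vector $\tau\in K$ with $\tau(s_b)=0$ lifts to a tangent vector of $\LL_R$ at $(\ell,b)$ which is killed by $de$. It is therefore killed by $u$, and $\beta(\tau)=0$. But $\beta$ does not depend on $b$, and the vectors obtained from two distinct points $b$ span $K$. Hence $\beta$ vanishes on all of $K$.

Every element of $M_x/\langle s_b\rangle$ is the image under $de$ of a tangent vector of $\LL_R$ lying over $K$. The covector $u(\ell,b)\in T_b^*B$ thus vanishes on $M_x/\langle s_b\rangle$. In other words,
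\begin{equation}\label{eq-leading}
u(\ell,b) \mbox{ is a multiple of } \xi_x.
\end{equation}

\medskip
\noindent\underline{Step III}: Fix a general $b$. As $\ell$ varies in an open subset of the dual variety $D\cap G_b$, the point of tangency $x$ fills an open subset of $Y_b$. The values of $\vartheta$ on $\tG_b$ lie in the image of $\varphi_b$, and so do those of $u$. By (\ref{eq-leading}), this image contains covectors $\xi_x$ spanning $T^*_bB$, which proves (b).

Also by (\ref{eq-leading}), the projectivised map $[u]$ has rank $m-1$ at a general point of $\{z=0\}\subset\tG_b$. Choose components $u_0,\dots,u_{m-1}$ of $u$ such that $u_0\neq0$ at that point, and such that the $u_i/u_0$ have independent differentials along $z=0$. The $m$ functions
\[
z^au_0,\quad u_1/u_0,\quad\dots,\quad u_{m-1}/u_0
\]
then have independent differentials for small $z\neq0$. They are functions of $\varphi_b(y)$. The Abel map $\exp(y)$ therefore has rank at least $m$. \EndProof

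\section{Bounds on the dimension}\label{sec-bounds}

We continue to assume (\ref{eq-assumption}), and we take $b$ very general.

\subsection{Types $A$ and $D$}

\begin{prop}\label{prop-AD}
If $\Phi$ is of type $A$ or $D$, then $m\le4$.
\end{prop}

\Proof In the standard models, the roots are $\varepsilon_i-\varepsilon_j$ in type $A$, where $\sum\varepsilon_i=0$, and $\pm\varepsilon_i\pm\varepsilon_j$ in type $D$. Choose $N>0$ with $N\varepsilon_1\in Q$, and let $O$ be the $W$-orbit of $N\varepsilon_1$. For each root $r$, the vector $Nr$ is a difference of two elements of $O$. By Proposition \ref{prop-cone}(a), it is enough to prove that
\begin{equation}\label{eq-two}
\dim\nu_\lambda(\tG_b)\le2\qquad(\lambda\in O).
\end{equation}

We may suppose that $\dim J_b\ge3$. Let $\Pi$ be the primitive part of $H^3(J_b,\QQ)$. It is irreducible, and contains the holomorphic three-forms. It is not a Tate twist of $V_b$, having level three. It varies non-trivially with $b$, since its monodromy is infinite. For very general $b$ it is therefore not a Tate twist of a factor of $H^*(Y)$. By the Lefschetz theorems, no Tate twist of $\Pi$ occurs in $H^*(Y_b)$.

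Now let $\mathcal{Y}\rightarrow G_b$ be the universal hyperplane section of $Y_b$, and $\mathcal{Y}^0$ the part lying over $G_b^0$. The Leray spectral sequence of $\mathcal{Y}^0\rightarrow G_b^0$ degenerates, and is compatible with mixed Hodge structures \cite{Arapura}. Up to a Tate twist, the weight three part of $H^3(G_b^0,\Lambda)$ is then a subquotient of the lowest weight part of $H^{m+1}(\mathcal{Y}^0)$, and so of $H^{m+1}(\mathcal{Y})$. As $\mathcal{Y}$ is a projective bundle over $Y_b$, we conclude that
\begin{equation}\label{eq-nomaps}
\mbox{every morphism of mixed Hodge structures } \Pi\rightarrow H^3(G_b^0,\Lambda) \mbox{ is zero.}
\end{equation}

For $\eta\in\Pi$, the assignment $\lambda\mapsto\nu_\lambda^*\eta$ defines a $W$-equivariant map from the permutation representation $\QQ[O]$ to $H^3(\tG_b,\QQ)$. In type $A$, one has $\QQ[O]=\Lambda_\ell\oplus\QQ$. In type $D$, the assignment is odd in $\lambda$, and so factors through the quotient $\Lambda_\ell$ of $\QQ[O]$. By (\ref{eq-nomaps}), the component along $\Lambda_\ell$ restricts to zero over $G_b^0$.

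Apply this, after complexifying, to a holomorphic three-form $\eta$. A non-zero holomorphic form on $\tG_b$ has non-zero class on every dense Zariski open set, so that the component along $\Lambda_\ell$ vanishes. The invariant component descends to a holomorphic three-form on $G_b\cong\PP^{n-1}$, and vanishes as well. Thus $\nu_\lambda^*\eta=0$ for all holomorphic three-forms $\eta$ on $J_b$, which is (\ref{eq-two}). \EndProof

\subsection{Type $E$}

Let $\tG_b\rightarrow\widehat G_b\rightarrow G_b$ be the Stein factorization. The variety $\widehat G_b$ is normal, and $\widehat G_b/W=G_b$.

\begin{lemma}\label{lemma-factor}
The Abel maps factor through $\widehat G_b$.
\end{lemma}

\Proof If not, there is a smooth projective curve $C$, mapping to the fiber of $\tG_b$ over some line $\ell\in G_b$, on which some $\nu_\lambda$ is not constant. The pull-back of $\LL$ to $C$ is $C\times\ell$, and $\nu_\lambda$ induces a homomorphism of abelian schemes
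\[
{\rm Jac}(C)\times(\ell\cap U)\longrightarrow J_{|\ell\cap U}.
\]
It is non-zero at $b$. As $J_b$ is simple, it is surjective at $b$, and hence everywhere.

The pull-back of $\sigma$ extends to a holomorphic two-form on ${\rm Jac}(C)\times\ell$, and so comes from ${\rm Jac}(C)$. It vanishes on the fibers over $\ell$, and is therefore zero. Thus $\sigma$ vanishes on $J_{|\ell\cap U}$. By (\ref{eq-exact}), the image of $\varphi_b$ annihilates $T_b\ell$. This contradicts Proposition \ref{prop-cone}(b). \EndProof

The next bound is analogous to Lazarsfeld's Barth-type theorem for branched coverings of projective space \cite{Lazarsfeld}. Lemma \ref{lemma-factor} takes the place of the smoothness of the covering.

\begin{prop}\label{prop-E}
If $\Phi$ has rank $k$, then $n\le k+1$. In particular, $n\le9$ in type $E$.
\end{prop}

\Proof By Proposition \ref{prop-cone}(a), there is a holomorphic one-form $\alpha$ on $J_b$ for which the closed semipositive $(1,1)$-form
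\[
\omega=\sqrt{-1}\sum_{r\in\Phi}\nu_r^*\alpha\wedge\overline{\nu_r^*\alpha}
\]
on $\tG_b$ is not zero. Its cohomology class is then non-zero. By Lemma \ref{lemma-factor}, this class comes from $H^2(\widehat G_b,\RR)^W=H^2(G_b,\RR)$. It is thus a non-zero multiple of the pull-back of the hyperplane class, and
\[
\int_{\tG_b}\omega^{n-1}\neq0.
\]
On the other hand, $\nu_\lambda^*\alpha$ is additive in $\lambda$. The forms $\nu_r^*\alpha$ span a space of dimension at most $k$, and $\omega$ has rank at most $k$ at every point. Hence $n-1\le k$. \EndProof

\section{From integrable systems to cubic fourfolds}\label{sec-classification}

\subsection{Adjoint linear systems}

We need one more consequence of finite monodromy.

\begin{lemma}\label{lemma-adjoint}
Assume (\ref{eq-assumption}), with $p\ge2$. For general $b$, the line bundle $K_{Y_b}+(p-1)H$ has no non-zero sections.
\end{lemma}

\Proof Let $\eta$ be a non-zero section. The dual variety of $Y_b$ is a hypersurface. We can therefore choose a Lefschetz pencil $s_0-ts_1$ on $Y_b$ whose member at $t=0$ has its node at a point $x$ with $\eta(x)\neq0$. For small $t\neq0$, the residue of
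\[
\frac{\eta}{(s_0-ts_1)^{p-1}}
\]
is a vanishing class in $F^pH^{2p-2}$ of the corresponding member, by the comparison of the Hodge filtration with the order of the pole. As the vanishing cohomology has type $(p-1,p-1)$, this residue is zero.

Take Morse coordinates at $x$, so that $s_0/s_1=z_1^2+\dots+z_{2p-1}^2$, and write $\eta/s_1^{p-1}=g\,dz_1\wedge\dots\wedge dz_{2p-1}$. The integral of the residue over the vanishing sphere $\delta_t$ is a non-zero multiple of
\[
\frac{d^{p-2}}{dt^{p-2}}\int_{\delta_t}\frac{g\,dz_1\wedge\dots\wedge dz_{2p-1}}{d(\sum z_i^2)}
=\frac{d^{p-2}}{dt^{p-2}}\left(t^{p-3/2}\left(c\,g(0)+c_1t+\dots\right)\right),
\]
with $c\neq0$. The exponent is not an integer and $g(0)\neq0$, so that this does not vanish, a contradiction. \EndProof

\subsection{Proof of Theorem \ref{thm-cubic}}

The hypotheses of the theorem amount to (\ref{eq-assumption}). By Propositions \ref{prop-AD} and \ref{prop-E}, either $m=4$, or else $m\ge6$ and $n\le9$.

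\medskip
{\it Case i) $m=4$.} Here $H^{3,1}(Y)\neq0$ and $V\neq0$. By adjunction theory (\cite{Fujita-adjoint}; see also \cite[Ch.\ 7]{BS}), one of the following holds:
\begin{enumerate}
\item $Y$ is a quadric, a $\PP^3$-bundle over a curve, or the blow-up of $\PP^4$ in a finite, possibly empty, set.
\item $Y$ is a fibration in quadrics over a curve.
\item $Y$ is a $\PP^2$-bundle over a smooth surface $S$, with linearly embedded fibers.
\item $Y$ is a del Pezzo fourfold, that is, $K_Y=-3H$.
\item $Y$ is the blow-up $\pi:Y\rightarrow Y'$ of a smooth fourfold in a finite, possibly empty, set, with exceptional divisors $E_i$, and $H=\pi^*H'-\sum E_i$, where $H'$ is ample and $K_{Y'}+2H'$ is nef.
\end{enumerate}
In case 1, one has $H^{3,1}(Y)=0$. The same holds in case 2. Indeed, over an affine open set of the curve the fibers are smooth three-dimensional quadrics, whose cohomology is spanned by the powers of $H$, and the components of the remaining fibers are rational threefolds. In case 3, a general hyperplane contains no fiber. Then $Y_b$ is a $\PP^1$-bundle over $S$, so that $b_3(Y_b)=b_3(Y)$ and $V=0$.

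In case 5, a general $Y_b$ is the blow-up, at the same points, of a smooth threefold $Z\in|H'|$, on which $K_Z+H'$ is nef. By H\"oring's theorem \cite{Horing}, a nef divisor on a smooth projective threefold which is the sum of the canonical divisor and an ample divisor has a non-zero section. Since
\[
K_{Y_b}+H=\pi^*(K_Z+H')+\sum(E_i\cap Y_b),
\]
this contradicts Lemma \ref{lemma-adjoint}.

We are left with case 4. By Fujita's classification \cite{Fujita-book}, a del Pezzo fourfold with $H$ very ample is a cubic, an intersection of two quadrics, a linear section of ${\rm Gr}(2,5)$, or $\PP^2\times\PP^2$. Only the cubic has $H^{3,1}\neq0$.

\medskip
{\it Case ii) $m\ge6$ and $n\le9$.} First, $Y$ is not a complete intersection. For then $Y_\ell$ would be a complete intersection of even dimension at least four, with non-zero primitive cohomology concentrated in a single Hodge type. By \cite{Rapoport}, it would be a quadric or an intersection of two quadrics. So would $Y$, and $P$ would be of type $(1,1)$.

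In particular $Y$ is not a hypersurface, so that $m=6$ and $n$ is $8$ or $9$. As $2m-n\ge2$, the Barth--Larsen theorem \cite{Larsen} gives ${\rm Pic}(Y)=\ZZ H$. As $3m>2(n-1)$, Zak's theorem on linear normality \cite{Zak} gives $h^0(Y,H)=n+1\le10$. Write $K_Y=-iH$. Then $K_{Y_b}+2H=(3-i)H$, and Lemma \ref{lemma-adjoint} gives $i\ge4$.

If $i\ge6$, then $Y$ is a linear space or a quadric. If $i=5$, it is a cubic, an intersection of two quadrics, or ${\rm Gr}(2,5)$ \cite{Fujita-book}. If $i=4$, it is a Fano manifold of coindex three, Picard number one and genus $h^0(Y,H)-5\le5$. With $H$ very ample, such a manifold is a complete intersection of type $(4)$, $(2,3)$ or $(2,2,2)$ \cite{Mu-Fano}. Complete intersections have been excluded, and the cohomology of ${\rm Gr}(2,5)$ is algebraic. This case therefore does not occur. \EndProof

\subsection{Proof of Theorem \ref{thm-systems}}

Assume (i) or (ii). If $m\ge4$, Proposition \ref{prop-finite} gives the hypotheses of Theorem \ref{thm-cubic}, and $Y$ is a cubic fourfold.

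If $m=2$, the same proposition says that $H^0(Y,K_Y)$ is spanned by a single non-zero form $\sigma_Y$, and that $\dim J_b=n$. Taking residues identifies $V_b^{1,0}$ with $H^0(K_Y+H)/s_bH^0(K_Y)$. Thus $h^0(K_Y+H)=n+1$, and the inclusions
\[
\sigma_Y\cdot M\subset\sigma_Y\cdot H^0(Y,H)\subset H^0(Y,K_Y+H)
\]
are equalities. The first equality says that $Y$ is linearly normal. By the theorem of Sommese and Van de Ven \cite{Sommese,VdV}, the system $|K_Y+H|$ has no base points when $H$ is very ample and $Y$ is not birationally ruled. The second equality then shows that $\sigma_Y$ vanishes nowhere. Hence $Y$ is a $K3$ surface or an abelian surface.

The converse implications are known, and are recalled in the next section. \EndProof

\section{Examples}\label{sec-examples}

\subsection{Symplectic surfaces}

Let $Y$ be a linearly normal $K3$ or abelian surface. For the isotropic form defined by $\sigma_Y$, the transpose of $\varphi_b$ sends $s\in M/\langle s_b\rangle$ to the residue of $s\sigma_Y/s_b$, up to a constant. This is an isomorphism onto $V_b^{1,0}$, and (i) holds. For (ii), one takes a moduli space of stable sheaves supported on the curves of $|H|$ in the $K3$ case \cite{Mu-symplectic,Be-K3}, and an Albanese fiber of the analogous space in the abelian case \cite{Debarre,Yoshioka}.

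The group $W$ is the symmetric group on the base points of a pencil. Up to a multiple, the Abel map of a root takes the difference of two points of the curve $Y_b$. Its image is a surface, so that equality holds in Proposition \ref{prop-cone}(a).

\subsection{Cubic fourfolds}

Condition (i) is proved in \cite{DM,LSV}. Condition (ii) is proved in \cite{LSV} for the general cubic fourfold, and in \cite{Sacca} for every smooth one. Here $Y_\ell$ is a cubic surface and $\Phi$ is of type $E_6$. A root is the difference of two skew lines, and the image of its Abel map is, up to a multiple, the theta divisor of $J_b$. Equality holds again in Proposition \ref{prop-cone}(a).

\subsection{Other Fano varieties}

Neither hypothesis of Theorem \ref{thm-cubic} can be dropped. For an intersection of two quadrics of even dimension $m$, the sections $Y_\ell$ have finite monodromy, of type $D_{m+1}$, and the $J_b$ are hyperelliptic Jacobians. But $P$ is of type $(1,1)$, and there is no two-form to pull back. For a Gushel--Mukai fourfold in $\PP^8$, the space $P^{2,0}$ is a line and $V$ has level one, exactly as for the cubic. The sections $Y_\ell$ are $K3$ surfaces, however, and the abelian varieties $J_b$ have dimension ten over a base of dimension eight.

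\end{document}
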